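# Bishop–Gromov comparison and displacement convexity from Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a bounded-degree graph that either is triangle-free with non-negative Ollivier–Ricci curvature, or has non-negative Ollivier sectional curvature. We prove a Bishop–Gromov inequality for arbitrary families of geodesics in $G$. We deduce that entropy is displacement convex along optimal quadratic transport, up to an additive constant depending only on the degree. We also deduce volume doubling, the Poincaré inequality, diffusivity and Gaussian heat kernel bounds. The proof uses the integrality of the edge weights, and this cannot be avoided: we construct a subgraph of $\mathbb Z^2$, with conductances bounded above and below, that has non-negative sectional curvature and is neither doubling nor diffusive.

## 1. Introduction

### 1.1 Background

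On a Riemannian manifold, non-negative Ricci curvature is equivalent both to Wasserstein contraction of the heat flow and to convexity of entropy along optimal transport [CMS, vRS]. It implies the Bishop–Gromov inequality, and hence volume doubling.

On graphs the two characterisations have led to separate theories. Contraction is Ollivier's definition of curvature [O1]. Discrete forms of displacement convexity were proposed in [BS, OV, EM, GRST]. In particular, Gozlan, Roberto, Samson and Tetali [GRST] proved convexity of entropy along mixtures of shortest paths on complete graphs and their products, and Rapaport and Samson [RS] later gave local criteria of a different kind. Ollivier [O2] asked how his curvature is related to displacement convexity, and whether it implies a Bishop–Gromov inequality (his Problem L).

For bounded-degree graphs of non-negative Ollivier–Ricci curvature, the following is known.

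* They are not expanders (Salez [S]).
* Transitive ones have polynomial growth and diffusive random walk (Brena, Hutchcroft and Münch [BHM]). These authors conjectured that both statements hold without transitivity.
* Without transitivity, growth is subexponential and the mean square displacement is at most $n^{1+o(1)}$ (Zhou [Z]).
* Polynomial growth without transitivity was announced in December 2026 [P1, P2]. I have not had access to the full texts of these preprints, and they are not used here.

Volume doubling is known under non-negative Bakry–Émery curvature (Guo, Huang and Huang [GHH]). That is a different hypothesis, although it follows from Ollivier's for certain regular triangle-free graphs [CKKLP]. To my knowledge, outside the transitive and Bakry–Émery settings, neither doubling nor diffusivity has been derived from Ollivier's Ricci or sectional curvature. Nor do I know of a theorem deriving displacement convexity from either of them.

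### 1.2 Setting

A *weighted graph* is a connected, locally finite graph with vertex set $V$, $|V|\ge2$, and symmetric conductances $w(x,y)\geq 0$. Write $x\sim y$ if $x\ne y$ and $w(x,y)>0$. Let $d$ be the graph distance, with balls $B(o,r)$ and spheres $S(o,r)$. Put $m(x)=\sum_y w(x,y)$. The lazy random walk $(X_n)$ has kernel
$$P(x,y)=\tfrac12\mathbf 1_{\{x=y\}}+\frac{w(x,y)}{2m(x)}.$$

A *graph of degree at most $\Delta$* is the case where $w(x,y)$ is the number of edges between $x$ and $y$, and $m\le\Delta$. Multiple edges and loops (counted twice) are allowed. Adding loops reduces the unnormalised Laplacian to this setting.

We write $\mathrm{Ric}\ge0$ if, for all $x\sim y$, some coupling $(X,Y)$ of $P(x,\cdot)$ and $P(y,\cdot)$ has $\mathbb E\,d(X,Y)\le1$. We write $\mathrm{Sec}\geq0$ if some coupling has $d(X,Y)\le 1$ almost surely [O2]. Our hypothesis lies between these two: for all $x\sim y$, some coupling satisfies
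$$\mathbb E\,d(X,Y)+\mathbb P\big(X=Y\notin\{x,y\}\big)\le 1. \tag{$\star$}$$
The extra term is the probability of meeting at a common neighbour of $x$ and $y$. Hence $(\star)$ holds for

* every triangle-free graph with $\mathrm{Ric}\ge0$, in particular every bipartite one;
* every graph with $\mathrm{Sec}\ge0$.

### 1.3 Results

In Theorems A–C, $G$ is a graph of degree at most $\Delta$ satisfying $(\star)$. The constants $N,C,c,\lambda$ depend only on $\Delta$, and $C,c$ may change from line to line.

**Theorem A (Bishop–Gromov).** *Let $A,T\subset V$ be finite and non-empty, with $d(A,y)=r$ for all $y\in T$. For an integer $0\le s\le r$, let*
$$T_s=\{z: d(A,z)=s,\ d(z,T)=r-s\}.$$
*Then*
$$|T|\le C\Big(\frac{r+1}{s+1}\Big)^{N}|T_s|. \tag{1}$$
*In particular, for every vertex $o$ and all $0\le s\le r$,*
$$|B(o,r)|\le C\Big(\frac{r+1}{s+1}\Big)^{N+1}|B(o,s)|,\qquad |S(o,r)|\le \frac{C}{r+1}|B(o,r)|. \tag{2}$$

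For a finitely supported probability measure $\nu$, put $\operatorname{Ent}(\nu)=\sum_x\nu(x)\log\nu(x)$. Call $z$ a *$t$-point* of $(x,y)$ if it lies on a geodesic from $x$ to $y$ and $|d(x,z)-t\,d(x,y)|<1$. A *$t$-interpolant* of $\nu_0,\nu_1$ is the law of a random $t$-point of $(X,Y)$, where $(X,Y)$ is a coupling of $\nu_0,\nu_1$ that minimises $\mathbb E\, d(X,Y)^2$.

**Theorem B (displacement convexity).** *Let $\nu_0,\nu_1$ be finitely supported probability measures and let $0<t<1$. There is a $t$-interpolant $\nu_t$ with*
$$\operatorname{Ent}(\nu_t)\le(1-t)\operatorname{Ent}(\nu_0)+t\operatorname{Ent}(\nu_1)+C. \tag{3}$$
*There is also one with*
$$\operatorname{Ent}(\nu_t)\le \operatorname{Ent}(\nu_1)+(N+1)\log(1/t)+C. \tag{4}$$

The error in (3) is independent of the measures, of the distance between them and of the size of the graph. Some error is necessary. The star $K_{1,\Delta}$ has $\mathrm{Sec}\ge0$, and uniform measures on two disjoint sets of leaves force $C\ge\log\lfloor\Delta/2\rfloor$.

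**Theorem C (random walk).** *For all $x\in V$ and $n\ge1$,*
$$\mathbb E_x\, d(x,X_n)^2\le Cn. \tag{5}$$
*For all $o\in V$, $r\ge1$ and $g:V\to\mathbb R$,*
$$\min_{a\in\mathbb R}\sum_{x\in B(o,r)}m(x)(g(x)-a)^2\le Cr^2\sum_{x,y\in B(o,\lambda r)}w(x,y)(g(x)-g(y))^2. \tag{6}$$
*If $G$ is infinite, it satisfies the parabolic Harnack inequality, and for $n\ge\max(1,d(x,y))$,*
$$\frac{c\,e^{-Cd(x,y)^2/n}}{|B(x,\sqrt n)|}\le P^n(x,y)\le\frac{C\,e^{-c\,d(x,y)^2/n}}{|B(x,\sqrt n)|}.$$

Inequality (5) proves the diffusivity conjecture of [BHM] under $(\star)$. The next theorem shows that the extension of that conjecture to uniformly elliptic conductances is false, and so is the Bishop–Gromov inequality in that generality.

**Theorem D (real weights).** *There is an infinite connected subgraph of $\mathbb Z^2$, with conductances in $[1/32,16]$ on its edges, that has $\mathrm{Sec}\ge0$ and the following property. For some vertex $o$, some $c>0$ and some sequences $R_k,n_k\to\infty$,*
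$$|B(o,2R_k)|\ge R_k^{\,c}\,|B(o,R_k)|,\qquad \mathbb E_o\,d(o,X_{n_k})\ge c\sqrt{n_k\log n_k}.$$

By the Carne–Varopoulos bound, $\sqrt{n\log n}$ is the largest order compatible with polynomial growth. Theorem D also shows that no argument which is insensitive to replacing integer weights by bounded real weights can derive doubling from Ollivier curvature.

**What is not proved.** I do not know whether Theorems A–C hold for unweighted graphs that have triangles and satisfy only $\mathrm{Ric}\ge0$. The extra term in $(\star)$ is used only in Lemma 2. The constants are not optimised, and the optimal coupling in Theorem B may depend on $t$.

**Method.** In a union of geodesics, orient the edges outwards and view them as a flow. Curvature implies that the sources of this flow again form a union of geodesics, as does the complement of the sinks. For a ball in $\mathbb Z^n$, for example, the sources lie on the coordinate hyperplanes. Integrality implies that the operation of passing to the sources terminates after boundedly many steps. This gives a notion of dimension, and Theorem A is proved by induction on it.

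## 2. Preliminaries

We quote three results from [BHM, Section 2]. They hold for every graph of degree at most $\Delta$ with $\mathrm{Ric}\ge0$. The first goes back to [S] and the second to [M].

**(F1)** If $x\sim y$, then $\|P^n(x,\cdot)-P^n(y,\cdot)\|_{TV}\le\sqrt{20\Delta/(n+1)}$.

**(F2)** If $\emptyset\neq W\subset\Lambda$ are finite and $\partial W$ is the set of edges leaving $W$, then
$$\frac{|\partial W|}{m(W)}\ge\frac1{4\Delta\operatorname{diam}\Lambda}\log\frac{m(\Lambda)}{2m(W)}.$$

**(F3)** Let $\rho=\mathbb E_xd(x,X_n)$. Then $\mathbb P_x(|d(x,X_n)-\rho|\ge a\sqrt n)\le2e^{-a^2/8}$ for all $a>0$, and
$$\rho^2\le32\,n\log\frac{9\,m(B(x,4\rho))}{2\,m(B(x,\rho/8))}.$$

We need uniform subexponential growth. Stronger bounds appear in [Z, P1, P2]. We include a short proof that covers multiple edges and loops.

**Lemma 1.** *If $G$ has degree at most $\Delta$ and $\mathrm{Ric}\ge0$, then $\log|B(x,r)|\le Cr^{4/5}$ for all $x$ and all integers $r\ge1$.*

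*Proof.* Let $H_n(x)=-\operatorname{Ent}(P^n(x,\cdot))$. By (F1), the measures $P^n(y,\cdot)$ with $y\in B(x,1)$ have a common part of mass $1-\varepsilon$, where $\varepsilon\le\Delta\sqrt{20\Delta/(n+1)}$. There are at most $\Delta+1$ of these measures. Joint convexity of relative entropy therefore gives
$$H_{n+1}(x)-\sum_yP(x,y)H_n(y)=\sum_yP(x,y)\,\mathrm{KL}\big(P^n(y,\cdot)\,\|\,P^{n+1}(x,\cdot)\big)\le\varepsilon\log(\Delta+1).$$
Hence $\sup_xH_n(x)\le C\sqrt n$. By reversibility and Jensen's inequality,
$$P^{2n}(x,x)\ge\Delta^{-1}\sum_yP^n(x,y)^2\ge\Delta^{-1}e^{-C\sqrt n}.$$

Let $h$ be the minimum of $|\partial W|/m(W)$ over non-empty $W\subset B(x,n)$. A walk that returns to $x$ at time $2n$ stays in $B(x,n)$. Cheeger's inequality for the walk killed outside this ball gives $P^{2n}(x,x)\le(1-h^2/4)^{2n}$. Thus $h\le Cn^{-1/4}$.

For $r\ge n$, apply (F2) to a minimising $W$ and $\Lambda=B(x,r)$. Since $\log m(W)\le Cn$, we obtain $\log|B(x,r)|\le C(n+rn^{-1/4})$. Take $n=\lceil r^{4/5}\rceil$. ∎

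From now on, fix an integer $N=N(\Delta)$ such that every such graph satisfies
$$|B(x,N)|<(1+1/\Delta)^N\quad\text{for all }x. \tag{7}$$

## 3. Proof of Theorem A

Put $f=d(A,\cdot)$. Write $x\lessdot y$ if $x\sim y$ and $f(y)=f(x)+1$. A finite set $D\subset V$ is *star-shaped* if $y\in D$ and $x\lessdot y$ imply $x\in D$. Let $\sigma_D(i)=|D\cap\{f=i\}|$. For $x\in D$ define
$$w_D^+(x)=\sum_{y\in D:\ x\lessdot y}w(x,y),\qquad w^-(x)=\sum_{z:\ z\lessdot x}w(z,x),\qquad\delta_D(x)=w_D^+(x)-w^-(x).$$
The divergence $\delta_D(x)$ is an integer, and it is non-decreasing in $D$.

### 3.1 Sources and sinks

Under $\mathrm{Ric}\geq 0$, the Laplacian of a distance function is non-increasing along geodesics [MW]. Under $(\star)$ this remains true after restriction to any star-shaped set.

**Lemma 2.** *If $D$ is star-shaped, $y\in D$ and $x\lessdot y$, then $\delta_D(y)/m(y)\le\delta_D(x)/m(x)$.*

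*Proof.* Let $(X,Y)$ be a coupling as in $(\star)$. Set
$$I=\mathbf 1\{X\notin D,\ f(X)=f(x)+1\},\qquad J=\mathbf 1\{Y\notin D,\ f(Y)=f(y)+1\}.$$
Then
$$\mathbb E[f(X)-I]=f(x)+\frac{\delta_D(x)}{2m(x)},\qquad\mathbb E[f(Y)-J]=f(x)+1+\frac{\delta_D(y)}{2m(y)}.$$
By $(\star)$, it suffices to prove the pointwise inequality
$$f(Y)-f(X)+I-J\le d(X,Y)+\mathbf 1\{X=Y\notin\{x,y\}\}. \tag{8}$$

Since $f$ is 1-Lipschitz, (8) holds unless $I=1$ and $J=0$. In that case $X\notin D$ and $f(X)=f(y)$, and there are three possibilities.

* If $X=Y$, both sides equal $1$, because $x,y\in D$.
* If $X\ne Y$ and $f(Y)\le f(X)$, the left side is at most $1\le d(X,Y)$.
* If $f(Y)=f(X)+1$, the left side equals $2$. Since $J=0$, we have $Y\in D$. As $D$ is star-shaped and $X\notin D$, the vertices $X$ and $Y$ are not adjacent. So $d(X,Y)\ge2$. ∎

For a star-shaped set $D$, define its *source set* and its *erosion* by
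$$\mathsf UD=\{x\in D:\delta_D(x)>0\},\qquad\mathsf ED=\{x\in D:\delta_D(x)\ge0\}.$$
By Lemma 2, both sets are star-shaped. Both operations preserve inclusion.

**Lemma 3.** *$\mathsf U^ND=\emptyset$ for every star-shaped $D$.*

*Proof.* Suppose $x\in\mathsf U^ND$. Put $W_0=\{x\}$. For $0\le j<N$, put
$$W_{j+1}=W_j\cup\{y\in\mathsf U^{N-j-1}D:\ z\lessdot y\text{ for some }z\in W_j\}.$$
By induction, $W_j\subset\mathsf U^{N-j}D\cap B(x,j)$.

Let $D'=\mathsf U^{N-j-1}D$. Every $z\in W_j$ has $\delta_{D'}(z)\ge1$, by integrality. In the sum of $\delta_{D'}$ over $W_j$, the edges inside $W_j$ cancel. The remaining positive terms come from edges that end in $W_{j+1}\setminus W_j$. Therefore
$$|W_j|\le\sum_{z\in W_j}\delta_{D'}(z)\le\Delta\,|W_{j+1}\setminus W_j|.$$
Hence $|B(x,N)|\ge|W_N|\ge(1+1/\Delta)^N$, contradicting (7). ∎

### 3.2 Flux under erosion

Fix a star-shaped set $D$ and put $D_k=\mathsf E^kD$. Define the flux into level $i$, and the strength of the sources on level $i$, by
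$$F_k(i)=\sum_{x\in D_k,\ f(x)=i}w^-(x),\qquad u_k(i)=\sum_{x\in D_k,\ f(x)=i}\max(\delta_{D_k}(x),0).$$
Both are non-increasing in $k$. Every vertex with $f\ge1$ has $w^-\ge1$. Hence
$$\sigma_D(i)\le F_0(i)\le\Delta\sigma_D(i)\quad(i\ge1),\qquad\sigma_{\mathsf UD_k}(i)\le u_k(i)\le\Delta\sigma_{\mathsf UD_k}(i)\quad(i\ge0). \tag{9}$$

**Lemma 4.** *Let $1\le s<r$ and $u_k^*=\max_{s\le i<r}u_k(i)$. Then*
$$F_0(s)\ge\sum_{k=0}^{s-1}u_k(s-1-k),\qquad F_0(r)\le F_0(s)+\Delta\sum_{k=0}^{r-1}u_k^*.$$

*Proof.* Since $D_k$ is star-shaped, $F_k(i+1)$ is the sum of $w^+_{D_k}(x)$ over the vertices $x\in D_k$ on level $i$.

The vertices of $D_{k+1}$ contribute exactly $F_{k+1}(i)+u_k(i)$ to this sum. A vertex of $D_k\setminus D_{k+1}$ satisfies
$$0\le w^+_{D_k}(x)\le w^-(x)-1\le(1-1/\Delta)\,w^-(x),$$
and the sum of $w^-$ over these vertices on level $i$ is $F_k(i)-F_{k+1}(i)$. Consequently
$$F_{k+1}(i)+u_k(i)\ \le\ F_k(i+1)\ \le\ \Big(1-\frac1\Delta\Big)F_k(i)+\frac1\Delta F_{k+1}(i)+u_k(i). \tag{10}$$
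Iterating the left inequality proves the first claim.

For the second, put $M_k=F_0(s)+\Delta\sum_{l=k}^{r-1}u_l^*$. We show by induction on $i=s,\dots,r$ that $F_k(i)\le M_k$ for $0\le k\le r-i$. For $i=s$ this follows from $F_k(s)\le F_0(s)$. The inductive step follows from the right inequality in (10), because
$$\Big(1-\frac1\Delta\Big)M_k+\frac1\Delta M_{k+1}+u_k^*=M_k.$$
Take $i=r$ and $k=0$. ∎

### 3.3 Induction on dimension

Let $c_0=1$ and $c_n=2^{n+2}\Delta^4c_{n-1}$.

**Proposition 5.** *If $D$ is star-shaped and $\mathsf U^nD=\emptyset$, then for all $0\le s\le r$,*
$$\sigma_D(r)\le c_n\Big(\frac{r+1}{s+1}\Big)^n\sigma_D(s).$$

*Proof.* For $n=0$ the set $D$ is empty. Let $n\ge1$ and assume the statement for $n-1$. The case $r=s$ is trivial. Suppose first that $1\le s<r$, and put $\rho=(r+1)/(s+1)$ and $j=\lceil s/2\rceil$.

The set $\mathsf UD_k$ is star-shaped, and $\mathsf U^{n-1}(\mathsf UD_k)\subset\mathsf U^nD=\emptyset$. For $0\le k<j$ we have $s-k\ge(s+1)/2$. The inductive hypothesis and (9) therefore give
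$$u_k^*\le\Delta c_{n-1}(2\rho)^{n-1}u_k(s-1-k)\qquad(0\le k<j).$$
The sequence $u_k^*$ is non-increasing, and $r/j\le4\rho$. By the first inequality of Lemma 4,
$$\sum_{k<r}u_k^*\le\frac rj\sum_{k<j}u_k^*\le2^{n+1}\Delta c_{n-1}\rho^nF_0(s).$$
By the second inequality of Lemma 4 and (9),
$$\sigma_D(r)\le\big(1+2^{n+1}\Delta^2c_{n-1}\rho^n\big)\Delta\,\sigma_D(s)\le2^{n+2}\Delta^3c_{n-1}\rho^n\sigma_D(s).$$
The case $s=0$ follows from this bound with $s=1$, since $\sigma_D(1)\le\Delta\sigma_D(0)$. ∎

*Proof of Theorem A.* The set $D=\{z:d(A,z)+d(z,T)=r\}$ is star-shaped, with $\sigma_D(r)=|T|$ and $\sigma_D(s)=|T_s|$. Lemma 3 and Proposition 5 give (1), with $C=c_N$.

Taking $A=\{o\}$ gives
$$|S(o,i)|\le c_N\Big(\frac{i+1}{l+1}\Big)^N|S(o,l)|\qquad(0\le l\le i).$$
Let $q=\lceil(r+1)/(s+1)\rceil$. Take $l=\lfloor i/q\rfloor$ and sum over $i\le r$. This gives $|B(o,r)|\le c_Nq^{N+1}|B(o,s)|$, which is the first bound in (2). For the second, take $i=r$ and sum over $\lfloor r/2\rfloor\le l\le r$. ∎

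## 4. Proof of Theorem B

We split an optimal plan along level sets of a Kantorovich potential, an idea used by Cavalletti [C] in metric measure spaces. We then reroute each piece using max-flow min-cut and Theorem A.

By linear programming duality, there are functions $\varphi$ on $\operatorname{supp}\nu_0$ and $\psi$ on $\operatorname{supp}\nu_1$ with
$$\psi(y)-\varphi(x)\le d(x,y)^2,$$
such that a coupling is optimal exactly when it is supported on the equality set $\Gamma$. Fix an optimal coupling $\pi$.

Put $s(\ell)=\lceil t\ell\rceil$ and $u(\ell)=\ell-s(\ell)=\lfloor(1-t)\ell\rfloor$. Both are non-decreasing in $\ell$. The *type* of a pair $(x,y)\in\Gamma$ at distance $\ell$ is $(\psi(y),u(\ell))$. A triple $(x,z,y)$ is *admissible* if $(x,y)\in\Gamma$, $d(x,z)=s(\ell)$ and $d(z,y)=u(\ell)$, where $\ell=d(x,y)$.

**Step 1: each $z$ is the middle point of admissible triples of at most $2/t$ types.**

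Let $(x,z,y)$ and $(x',z,y')$ be admissible, with lengths $s+u$ and $s'+u'$. Then
$$\begin{aligned}\psi(y)-\varphi(x)&=(s+u)^2,&\psi(y)-\varphi(x')&\le(s'+u)^2,\\ \psi(y')-\varphi(x')&=(s'+u')^2,&\psi(y')-\varphi(x)&\le(s+u')^2.\end{aligned}$$
If $u=u'$, these relations give $\psi(y)=\psi(y')$, so the types agree.

In general they give $(s-s')(u-u')\le0$. If $u\ne u'$, monotonicity of $s(\cdot)$ and $u(\cdot)$ forces $s=s'$. The two lengths then differ by less than $1/t$, so $|u-u'|<1/t$. Hence at most $1+1/t\le2/t$ types occur.

**Step 2: rerouting.**

Fix a type $(b,u)$ and an integer $k\ge0$. Let $\pi'$ be the restriction of $\pi$ to the pairs of this type with $2^{-k-1}<\nu_1(y)\le2^{-k}$, and suppose $\pi'\neq0$. Let $\alpha,\beta$ be its marginals, with supports $\mathcal X,\mathcal Y$. Put $M=c_Nt^{-N}$.

*Claim.* There is a measure on admissible triples of type $(b,u)$ whose outer marginals are $\alpha$ and $\beta$, and whose middle marginal is at most $M2^{-k}$ at every vertex.

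For $x\in\mathcal X$, the number $\ell_x=\sqrt{b-\varphi(x)}$ is an integer with $u(\ell_x)=u$. Every $y\in\mathcal Y$ satisfies $d(x,y)\ge\ell_x$, with equality exactly when $(x,y)\in\Gamma$.

Form a finite network with three layers of nodes:

* nodes $x\in\mathcal X$, of capacity $\alpha(x)$;
* nodes $z$ within distance $u$ of $\mathcal Y$, of capacity $M2^{-k}$;
* nodes $y\in\mathcal Y$, of capacity $\beta(y)$.

Join $x$ to $z$ if $d(x,z)=\ell_x-u$, and join $z$ to $y$ if $d(z,y)=u$. These arcs have infinite capacity. Every path $x\to z\to y$ has $d(x,y)\le\ell_x$, so it is an admissible triple of type $(b,u)$. By max-flow min-cut, it suffices to show that every set of nodes meeting all such paths has capacity at least the total mass of $\pi'$.

Given such a set, let $\mathcal X'\subset\mathcal X$ and $\mathcal Y'\subset\mathcal Y$ be the outer nodes that it omits. It must contain the set $Z$ of middle nodes of paths from $\mathcal X'$ to $\mathcal Y'$. Let
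$$T=\{y\in\mathcal Y':(x,y)\in\Gamma\text{ for some }x\in\mathcal X'\}.$$
We show that $|T|\le M|Z|$, and may assume that $T\ne\emptyset$. Let $r$ be the least non-negative integer with $u(r)=u$. Put
$$s=r-u=\lceil tr\rceil,\qquad A=\bigcup_{x\in\mathcal X'}B(x,\ell_x-r).$$
Then $d(A,y)=r$ for all $y\in T$. If $z\in T_s$, then $d(z,y)=u$ for some $y\in T$, and $d(x,z)\le\ell_x-u$ for some $x\in\mathcal X'$. The latter is an equality because $d(x,y)\ge\ell_x$. Hence $T_s\subset Z$. Since $(r+1)/(s+1)\le1/t$, Theorem A gives $|T|\le M|Z|$.

It follows that
$$\pi'(\mathcal X'\times\mathcal Y')\le\beta(T)\le2^{-k}|T|\le M2^{-k}|Z|.$$
So the total mass of $\pi'$ is at most $\alpha(\mathcal X\setminus\mathcal X')+\beta(\mathcal Y\setminus\mathcal Y')+M2^{-k}|Z|$. This proves the claim.

**Step 3: entropy.**

Add the measures from Step 2 over all $(b,u,k)$. The result is a probability measure on admissible triples with outer marginals $\nu_0$ and $\nu_1$. Its endpoint coupling is supported on $\Gamma$, so its middle marginal $g$ is a $t$-interpolant.

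Write $g=\sum_kg_k$ according to the value of $k$. Steps 1 and 2 give
$$g_k\le a_k:=(2M/t)\,2^{-k}.$$
The total mass of $g_k$ is the $\nu_1$-measure of $\{y:2^{-k-1}<\nu_1(y)\le2^{-k}\}$. Therefore
$$\sum_{k,z}g_k(z)\log a_k\le\operatorname{Ent}(\nu_1)+\log(4M/t).$$
For each $z$ with $g(z)>0$, the inequality $\log v\le\sqrt v$ gives
$$\sum_kg_k(z)\log\frac{g(z)}{a_k}\le\sum_{k:\ a_k<g(z)}\sqrt{a_k\,g(z)}\le\frac{g(z)}{1-2^{-1/2}}\le4g(z).$$
Adding these bounds yields $\operatorname{Ent}(g)\le\operatorname{Ent}(\nu_1)+\log(4M/t)+4$. This is (4).

Exchanging $\nu_0$ and $\nu_1$ gives another $t$-interpolant, with entropy at most $\operatorname{Ent}(\nu_0)+(N+1)\log\frac1{1-t}+C$. The smaller of the two bounds is at most their average with weights $t$ and $1-t$. Since $-t\log t-(1-t)\log(1-t)\le\log2$, this proves (3). ∎

As in [GRST], duality gives a Prékopa–Leindler inequality.

**Corollary 6.** *Let $h_0,h_1,h:V\to[0,\infty)$. Suppose that $h(z)\ge h_0(x)^{1-t}h_1(y)^t$ whenever $z$ is a $t$-point of $(x,y)$. Then*
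$$\sum h\ge c\Big(\sum h_0\Big)^{1-t}\Big(\sum h_1\Big)^t.$$

*Proof.* We may assume that $h_0$ and $h_1$ are non-zero and finitely supported. Take $\nu_i$ proportional to $h_i$, and take $\nu_t$ as in (3). By Jensen's inequality and the hypothesis,
$$\log\sum h\ge\nu_t(\log h)-\operatorname{Ent}(\nu_t)\ge(1-t)\log\sum h_0+t\log\sum h_1-C.\qquad∎$$

## 5. Proof of Theorem C

By (2), the volume ratio in (F3) is bounded by a constant. Hence $\mathbb E_xd(x,X_n)\le C\sqrt n$. The concentration bound in (F3) then gives (5).

The strong Markov property and (5) give, for $R>0$,
$$\mathbb P_x\Big(\max_{k\le n}d(x,X_k)\ge R\Big)\le2\sup_{y,\ k\le n}\mathbb P_y\big(d(y,X_k)\ge R/2\big)\le\frac{Cn}{R^2}. \tag{11}$$

Let $B=B(o,r)$ and $n=\lceil1280\Delta r^2\rceil$. By (F1), $\|P^n(x,\cdot)-P^n(y,\cdot)\|_{TV}\le1/4$ for all $x,y\in B$. By (11), we can choose $\lambda=\lambda(\Delta)$ so that a walk started in $B$ leaves $B'=B(o,\lambda r)$ by time $n$ with probability at most $1/8$.

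Let $Q$ be the kernel on $B'$ obtained from $P$ by suppressing the moves that leave $B'$. It is lazy and reversible with respect to $m$. For $x,y\in B$ we have
$$\sum_z\min\big(Q^n(x,z),Q^n(y,z)\big)\ge\tfrac12.$$
Put $e(x)=\sum_zQ^n(x,z)(g(x)-g(z))^2$. Averaging the inequality
$$(g(x)-g(y))^2\le2(g(x)-g(z))^2+2(g(y)-g(z))^2$$
over this common part gives $(g(x)-g(y))^2\le4e(x)+4e(y)$. The left side of (6) is therefore
$$\frac1{2m(B)}\sum_{x,y\in B}m(x)m(y)(g(x)-g(y))^2\le4\sum_{x\in B'}m(x)e(x)=8\langle g,(I-Q^n)g\rangle_m.$$
The spectrum of $Q$ lies in $[0,1]$, so this is at most
$$8n\langle g,(I-Q)g\rangle_m=2n\sum_{x,y\in B'}w(x,y)(g(x)-g(y))^2.$$
This proves (6).

Under volume doubling, Jerison's covering argument [J] reduces the dilation $\lambda$ in (6) to $2$. Delmotte's theorem [D] applies to a reversible lazy walk whose transition probabilities along edges are bounded below. It states that doubling and this Poincaré inequality together are equivalent to the parabolic Harnack inequality, and to two-sided Gaussian bounds, with quantitative dependence of the constants. This gives the remaining assertions. ∎

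## 6. Proof of Theorem D

The graph is a strip around the diagonal of $\mathbb Z^2$. Its width grows exponentially over long stretches, at a very slow rate. We first show how to widen the strip by one unit.

### 6.1 Profiles

A *profile of length $L$* is a probability vector $\omega$ with positive entries $\omega(1),\dots,\omega(L)$, extended by zero. Define
$$p_\omega(j)=\frac{\omega(j+1)}{\omega(j)+\omega(j+1)}\quad(0\le j\le L),\qquad p_\omega(j)=0\quad(j>L).$$
If $\omega$ is log-concave, then $p_\omega$ is non-increasing.

A *transfer at $j$*, where $1\le j\le L$, replaces $\omega$ by a profile that differs from it only in the entries $j$ and $j+1$. A transfer at $L$ may increase the length by one.

**Lemma 7.** *Suppose that $\omega,\omega'$ are log-concave profiles that are equal or related by one transfer. Then $p_\eta(j)\ge p_{\eta'}(j+1)$ for all $\eta,\eta'\in\{\omega,\omega'\}$ and all $j\ge0$.*

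*Proof.* A transfer at $i$ moves $p(i)$ in one direction, moves $p(i\pm1)$ weakly in the opposite direction, and fixes the other values.

If $p_\eta(j)\ge p_{\eta'}(j)$, the claim follows from monotonicity of $p_{\eta'}$. Otherwise the preceding observation gives $p_{\eta'}(j+1)\le p_\eta(j+1)\le p_\eta(j)$. ∎

Let $\gamma_L$ be the profile of length $L$ with $\gamma_L(i)$ proportional to $e^{-i^2/(2L^2)}$.

**Lemma 8.** *For $L\ge1000$, one can pass from $\gamma_L$ to $\gamma_{L+1}$ by at most $L^5/2$ transfers. Only the first transfer changes the length. Every profile along the way is log-concave, with positive entries between $\frac1{16(L+1)}$ and $\frac{16}{L+1}$.*

*Proof.* At interior indices, write
$$\kappa_\omega(i)=2\log\omega(i)-\log\omega(i-1)-\log\omega(i+1).$$
Then $\kappa_{\gamma_L}=L^{-2}$, and the entries of $\gamma_L$ are within a factor $2$ of each other.

First move one quarter of $\gamma_L(L)$ to the entry $L+1$, and call the result $\eta_0$. This increases $\kappa(L-1)$ and gives
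$$\kappa_{\eta_0}(L)=\log\frac94-\frac{2L-1}{2L^2}\ge L^{-2}.$$

For $0\le\theta\le1$, let $\eta_\theta$ be the profile proportional to $\eta_0^{1-\theta}\gamma_{L+1}^\theta$. It satisfies $\kappa_{\eta_\theta}\ge(L+1)^{-2}$, and its entries are within a factor $8$ of each other. The oscillation of $\log(\gamma_{L+1}/\eta_0)$ is at most $\log16<3$, so $\|\eta_\theta-\eta_{\theta'}\|_1\le3|\theta-\theta'|$.

Let $h=1/(200(L+1)^3)$. Pass from $\eta_\theta$ to $\eta_{\theta+h}$ by transfers at $1,2,\dots,L$, where the transfer at $j$ sets the entry $j$ to its new value. Each intermediate vector differs from $\eta_\theta$ by at most $3h$ in each entry. This is a relative change of at most $24(L+1)h$. It changes $\kappa$ by at most $192(L+1)h<(L+1)^{-2}$. So all intermediate vectors are log-concave profiles satisfying the stated bounds.

The total number of transfers is $1+200L(L+1)^3\le L^5/2$. ∎

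### 6.2 The graph

Put
$$\Lambda_0=1000,\qquad\Lambda_{k+1}=\Lambda_k^2,\qquad \tau_k=\Lambda_{k+1}^7,\qquad r_0=0,\qquad r_{k+1}=r_k+\tau_k,\qquad a_k=\frac{\log\Lambda_k}{\tau_k}.$$
Define
$$\Phi_r=\Lambda_k\,e^{a_k(r-r_k)}\qquad(r_k\le r\le r_{k+1}).$$
The sequence $\Phi$ is increasing, and it is log-concave because $a_k$ decreases. On the $k$-th stretch its increments are at most $a_k\Lambda_{k+1}\le\Lambda_{k+1}^{-5}/2$. Hence, for every integer $L\ge1000$, the interval $I_L=\{r:L\le\Phi_r<L+1\}$ contains at least $L^5$ integers.

Choose profiles $\omega_0,\omega_1,\dots$ as follows. At the first index of $I_L$ the profile is $\gamma_L$. Then perform the transfers of Lemma 8 in order, inserting idle steps so that a transfer at $j$ leads from $\omega_{r-1}$ to $\omega_r$ only when $j\equiv r\pmod2$. This takes at most $L^5$ steps. Remain at $\gamma_{L+1}$ until the first index of $I_{L+1}$.

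Let $L_r$ be the length of $\omega_r$, and set $\omega_{-1}=\omega_0$ and $\Phi_{-1}=0$. By construction,
$$\omega_r(j)+\omega_r(j+1)=\omega_{r-1}(j)+\omega_{r-1}(j+1)\qquad\text{whenever } j\equiv r\pmod 2. \tag{12}$$

The vertex set is
$$V=\{(r,j):r\ge0,\ 0\le j\le L_r,\ j\equiv r\ (\mathrm{mod}\ 2)\}.$$
We call $r$ the *level* of $(r,j)$. Join $(r,j)$ and $(r+1,j')$ whenever $|j-j'|=1$, with conductance
$$\Phi_r\,\omega_r(\max(j,j')).$$
By (12), every vertex $(r+1,j')$ has $j'\le L_r$, so this conductance is positive. By Lemma 8 it lies in $[1/32,16]$. After a rotation and rescaling, the graph is a connected induced subgraph of $\mathbb Z^2$.

### 6.3 Curvature

Let $Q=2P-I$ be the non-lazy kernel. By (12), from $x=(r,j)$ it moves up one level with probability
$$b_r=\frac{\Phi_r}{\Phi_r+\Phi_{r-1}},$$
and otherwise it moves down. Log-concavity of $\Phi$ gives $1=b_0\ge b_1\ge b_2\ge\cdots$.

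Given an upward move, $j$ increases with probability $p(x):=p_{\omega_r}(j)$. Given a downward move, it increases with probability $p^*(x):=p_{\omega_{r-1}}(j)$.

Consider an edge from $x=(r,j)$ to $y=(r+1,j+1)$. Lemma 7 gives
$$p(x)\ge p(y),\qquad p^*(x)\ge p^*(y),\qquad p(x)\ge p^*(y). \tag{13}$$
We can therefore let both walks make the step $(1,-1)$ with probability
$$\alpha=b_{r+1}(1-p(x)),$$
and let both make the step $(-1,1)$ with probability
$$\beta=(1-b_r)\,p^*(y).$$
After either of these moves the walks are adjacent, since the subgraph is induced.

Now $Q(x,y)=b_rp(x)$ and $Q(y,x)=(1-b_{r+1})(1-p^*(y))$. Hence
$$\alpha+\beta+Q(x,y)+Q(y,x)=1+(b_r-b_{r+1})\big(p(x)-p^*(y)\big)\ge1.$$
So the remaining mass $1-\alpha-\beta$ can be coupled in such a way that the first walk moves to $y$ or the second moves to $x$. In either case the walks are again adjacent.

For an edge from $(r,j)$ to $(r+1,j-1)$, Lemma 7 gives the reverse of the inequalities (13). The same argument then applies with $p,p^*$ replaced by $1-p,1-p^*$ and the steps reflected.

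Finally, let the two lazy walks hold simultaneously. This proves $\mathrm{Sec}\ge0$.

### 6.4 Volume and displacement

Let $o=(0,0)$. Level $r$ contains $\asymp\Phi_r$ vertices, and their distances from $o$ lie between $r$ and $r+\Lambda_0$. Also $r_k=o(\tau_k)$.

**Volume.** Put $R_k=\lceil r_{k+1}/2\rceil+\Lambda_0$. The ball $B(o,2R_k)$ contains the last quarter of the $k$-th stretch, so it has at least $c\,\tau_k\Lambda_k^{7/4}$ vertices. For large $k$, the ball $B(o,R_k)$ lies below level $r_k+5\tau_k/8$, so it has at most $C\tau_k\Lambda_k^{13/8}$ vertices. The ratio is at least $c\Lambda_k^{1/8}$, while $R_k\asymp\Lambda_k^{14}$. This proves the first assertion, after discarding finitely many $k$.

**Displacement.** Let $\xi_n$ be the level of $X_n$. Its drift at level $r$ is $b_r-\frac12$. This is always positive, and it is at least $a_k/5$ for $r\le r_{k+1}$. In particular, $\mathbb E_o\xi_n$ is non-decreasing in $n$.

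Put $n_k=\lceil5r_{k+1}/a_k\rceil$, and suppose that $\mathbb E_o\xi_{n_k}<r_{k+1}/2$. Markov's inequality then gives $\mathbb P_o(\xi_i\le r_{k+1})\ge1/2$ for every $i\le n_k$. Summing the drifts gives
$$\mathbb E_o\xi_{n_k}\ge n_ka_k/10\ge r_{k+1}/2,$$
a contradiction. Hence $\mathbb E_od(o,X_{n_k})\ge r_{k+1}/2$.

Since $n_k\asymp \tau_k^2/\log\Lambda_k$ and $\log n_k\asymp\log\Lambda_k$, we have $r_{k+1}\asymp\sqrt{n_k\log n_k}$. This proves the second assertion. ∎
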